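\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\HH{{\mathfrak H}}
\def\ii{{\rm i}}
\newcommand{\OOO}{\mathscr O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\im}{Im}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{On canonical models of Hilbert modular varieties}
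\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_{ch}$ be the convex hull compactification of a Hilbert modular variety of dimension $n$, with boundary $D$ and Hodge bundle $L$. We prove that $12L-nD$ is nef, and that for $\SL_2(\OOO)$ the constant $12$ is optimal over every totally real field. This determines the canonical model of every Hilbert modular variety of dimension at least six. We also determine the canonical model at level one for all but finitely many cubic and quintic fields, and for quartic fields with no subfield of small discriminant. It is obtained from $X_{ch}$ by flipping and contracting an explicit list of modular curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $n\geq2$ with ring of integers $\OOO$, and let $\Lambda\subset F^2$ be an $\OOO$-lattice of rank two. Let $\Gamma$ have finite index in $\Gamma(1)=\SL(\Lambda)$. The convex hulls of the totally positive translations at the cusps define a toroidal compactification $X_{ch}$ of $X^\circ=\Gamma\backslash\HH^n$. We write $D$ for its boundary, $L$ for the $\QQ$-line bundle of modular forms of parallel weight one, and $K=2L-D$ for its canonical class. Borisov and Gunnells \cite{BG} showed that $X_{ch}$ is the canonical model when $F$ is the cubic field of discriminant $49$ and $\Gamma$ is the principal congruence subgroup at the prime over $7$. We ask what the canonical model is in general, and prove the following.

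\begin{enumerate}
\item The class $12L-nD$ is always nef. For $\Gamma=\SL_2(\OOO)$, the class $L-tD$ is ample if and only if $0<t<n/12$ (Corollary \ref{cor:nef}). This comes from a sharp lower bound for the degree of a curve, which is attained only by the diagonal modular curves (Theorem \ref{thm:sharp}).
\item A nonisotrivial semistable abelian variety of dimension $n$ over the function field of a complex curve, with multiplication by $\OOO$, has Faltings height at least $\frac n{12}\sum c_x^{1/n}$. Here $c_x$ is the order of the component group at a place $x$ of bad reduction (Corollary \ref{cor:height}).
\item Suppose that $\Gamma\subset\Gamma(\fn)$ and $n\Norm(\fn)^{1/n}\geq6$. For $n\geq 6$ this is no restriction on $F$ or $\Gamma$. Then $X_{ch}$ is the canonical model, except in three cases where diagonal curves may have to be contracted (Theorem \ref{thm:high}).
\item Suppose that $n$ is $3$, $4$ or $5$, that $\Gamma=\Gamma(1)$, and that all subfields of $F$ other than $\QQ$ have large discriminant. Then the curves with $K\cdot C\leq0$ are exactly the modular curves of Table \ref{table}. The canonical model is obtained by flipping those of negative degree and contracting the others, and there is an exact formula for its volume (Theorem \ref{thm:low}). For threefolds the flipped curves are copies of $X(1)$ and $X_0(2)$.
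\end{enumerate}

The bound on the discriminants in (4) has not been computed, and we do not settle the small fields that it excludes. The threefold of \cite{BG} lies just outside the range of (3), which for $n=3$ requires $\Norm(\fn)\geq8$. In degree four the condition on subfields cannot be dropped (Remark \ref{rem:five}).

These questions go back to the work of Hirzebruch, Van de Ven and Zagier on surfaces \cite{HV,HZ}, which led to the conjecture that a minimal model is reached by blowing down certain configurations of modular and resolution curves; see \cite{vdG}, and see \cite{vdGmin,BP} for principal congruence subgroups. Statement (4) is an analogue of that conjecture in higher dimension, where earlier work has mostly concerned the Kodaira dimension \cite{Tsu,Gru,Logan}. Statements (1) and (3) are counterparts of Shepherd-Barron's theorems on the perfect cone compactification of $\mathcal A_g$ \cite{SB}.

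The closest earlier result is due to Bakker and Tsimerman \cite{BT}. They measure the area of a curve inside disjoint horoballs, which gives Theorem \ref{thm:sharp} with $4\pi$ in place of $12$. The ampleness in (3) can be deduced from their estimate when $n\Norm(\fn)^{1/n}>2\pi$. The ratio $12/4\pi$ is the optimal density of a horodisc packing of the hyperbolic plane \cite{Bor}, and to gain it we must also account for the area between the horoballs. We do so by writing the norm of the discriminant $\eta^{24}$ as a function of the distances to the two nearest cusps, and evaluating the same function on $\HH^n$. A different lower bound for Faltings heights, for principally polarized abelian varieties, follows from \cite{dJS}. The proof of (4) uses the growth of the area of a curve near a totally geodesic subspace, an idea that we take from \cite{HT,BTfm}.

The paper is arranged as follows. Section \ref{s:cusps} fixes notation. Section \ref{s:eta} proves a concavity property of $\eta^{24}$, and section \ref{s:sharp} turns it into the sharp bound. Section \ref{s:high} proves (3). Sections \ref{s:modular} and \ref{s:other} treat the modular curves and the remaining curves for fields of large discriminant, and section \ref{s:low} proves (4).

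\section{Cusps, compactifications and curves}\label{s:cusps}
Here we set up notation and recall some standard material, for which see \cite{Freitag,vdG}. We regard $F$ as a subset of $\RR^n$, and write $\av a=\frac1n\sum a_j$ for $a\in\CC^n$. Operations on vectors are taken coordinatewise. The group $\Gamma(\fn)$ is the kernel of the action of $\Gamma(1)$ on $\Lambda/\fn\Lambda$.

A \emph{cusp} is a line $\kappa=Fe$ in $F^2$. Write $e=(a,c)^t$ and $\Lambda\cap\kappa=\fa e$, and let $\fb$ be the fractional ideal $\bigwedge^2\Lambda$. For $z=x+\ii y\in\HH^n$ put
\[
\mu_\kappa(z)=\Bigl(\frac{\Norm\fb}{\Norm\fa^2}\prod_j\frac{y_j}{|c_jz_j-a_j|^2}\Bigr)^{1/n},
\qquad b_\kappa=\log\mu_\kappa,\qquad \mu=\max_\kappa\mu_\kappa .
\]
The group $\Gamma(1)$ permutes the $\mu_\kappa$. On a compact set only finitely many of them exceed a given positive number.

Let $g=(e,f)\in\GL_2(F)$. We call $\zeta=g^{-1}z\in(\CC\setminus\RR)^n$ the \emph{coordinate} of $g$, and put $Y=|\im\zeta|$. Number the cusps spanned by $e$, $f$, $e+f$ as $1,2,3$, with ideals $\fa_1,\fa_2,\fa_3$. Substitution gives
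\begin{equation}\label{eq:three}
\begin{gathered}
b_1=c_1+\av{\log Y},\qquad b_2=c_2+\av{\log (Y/|\zeta|^2)},\\
b_3=c_3+\av{\log (Y/|\zeta-1|^2)},
\end{gathered}
\end{equation}
where the constants satisfy
\begin{equation}\label{eq:ckl}
c_k+c_l=-\tfrac2n\log\Norm\fd_{kl}\leq0,\qquad \fd_{kl}=\fa_k\fa_l\det(g)\fb^{-1}\subset\OOO\qquad(k\neq l).
\end{equation}
The norm of $\fd_{12}$ is the index of $\fa_1e\oplus\fa_2f$ in $\Lambda$. In particular
\begin{equation}\label{eq:two}
\mu_1\mu_2=e^{c_1+c_2}\prod_j(\sin^2\arg\zeta_j)^{1/n}\leq1,
\end{equation}
so the horoballs $\{\mu_\kappa>1\}$ are disjoint.

Suppose that $\det g$ is totally positive and $\kappa=Fe$. The translations $\zeta\mapsto\zeta+\lambda$ induced by $\Gamma(1)$ form a fractional ideal $M$, and
\[
\mu_\kappa=\nu(\im\zeta),\qquad\text{where }\ \nu(\lambda)=(\lambda_1\cdots\lambda_n/\Norm M)^{1/n}.
\]
Let $M_\Gamma\subset M$ be the translations induced by $\Gamma$, and let $\Pi$ be the convex hull of $M_\Gamma\cap\RR_{>0}^n$. Let $h$ be the function on $\RR^n_{>0}$ that is homogeneous of degree one and equals $1$ on $\partial\Pi$. If $\Gamma\subset\Gamma(\fn)$ then $M_\Gamma\subset\fn M$. Since the sets $\{\nu\geq t\}$ are strictly convex, we then have
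\begin{equation}\label{eq:hnu}
h\leq\Norm(\fn)^{-1/n}\nu,
\end{equation}
with equality only on rays through generators of $\fn M$.

The cones over the faces of $\Pi$ define $X_{ch}$, with a morphism to the Baily--Borel compactification $X$ \cite{AMRT,Ehlers}. The units permute these cones freely, so $X_{ch}$ is locally toric along $D$. By toric geometry it has canonical singularities there \cite{Reid}, the divisor $D$ is $\QQ$-Cartier with support function $h$, and $-D$ is ample over $X$. Thus $L-tD$ is ample for small $t>0$. The elliptic fixed points are isolated, so $K=2L-D$.

By a \emph{curve in $X$} we mean a nonconstant map to $X$ from a smooth connected projective curve $C$ that lifts to the variety of a torsion-free subgroup of finite index. Every irreducible curve of $X_{ch}$ not contained in $D$ is the image of such a map. Let $C^\circ$ be the preimage of $X^\circ$. Near a puncture $x\in C\setminus C^\circ$ with local parameter $t$ we have
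\[
\zeta=\lambda_x\frac{\log t}{2\pi\ii}+(\text{holomorphic}),\qquad \lambda_x\in M_\Gamma\cap\RR^n_{>0}.
\]

Along a holomorphic disc $z(t)$ in $\HH^n$ we write $\nabla=2\ii\,\partial_t$, $\Delta=4\partial_t\partial_{\bar t}$, and
\[
\xi=\zeta'/\im\zeta,\qquad A=\av{|\xi|^2}.
\]
The area density $A$ does not depend on $g$. For every cusp,
\begin{equation}\label{eq:b}
\Delta b_\kappa=-A,\qquad|\nabla b_\kappa|^2\leq A .
\end{equation}
Let $\Area(C)$ be the integral of $A$ over $C^\circ$. Then, using \cite{Mum} for the first formula,
\begin{equation}\label{eq:degrees}
L\cdot C=\frac n{4\pi}\Area(C),\qquad D\cdot C=\sum_xh(\lambda_x).
\end{equation}
All our estimates come from the following form of Green's formula.

\begin{lemma}\label{lem:green}
Let $\varphi$ be a locally integrable function on $C^\circ$ that is bounded above. Suppose that $\Delta\varphi\geq w$ as distributions, where $w$ is a density with integrable negative part. Suppose also that $\varphi\leq(a_x+o(1))\log|t|$ at finitely many points $x\in C$, with $a_x\geq0$. Then $2\pi\sum a_x+\int w\leq0$.
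\end{lemma}

\begin{proof}
Locally on $C$, add to $\varphi$ the logarithmic potential of the negative part of $w$. The sum is subharmonic off the punctures and bounded above, so it extends subharmonically. Hence $\Delta\varphi$ is a measure on $C$ that dominates $w$ and has an atom of mass at least $2\pi a_x$ at $x$. Its total mass is zero.
\end{proof}

\section{A concavity property of the discriminant}\label{s:eta}
This section concerns a single variable $\tau=x+\ii y\in\HH$. Put $r=|\tau|$, $q=e^{-2\pi y}$, $s=2\pi x$, and
\[
H=\log|\eta(\tau)|^{24}=-2\pi y-24\sum_{m\geq1}\frac{\sigma(m)}mq^m\cos ms,\qquad \Psi=H+6\log y,
\]
where $\sigma(m)$ is the sum of the divisors of $m$. The function $\Psi$ is invariant under $\SL_2(\ZZ)$ and under $\tau\mapsto-\bar\tau$. It is a real analytic function of $x^2$ and $y$, and hence of
\[
u=\log y,\qquad v=\log(y/r^2).
\]
Computing $\Delta\Psi=-6/y^2$ in these variables gives
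\begin{equation}\label{eq:pde}
\Psi_{uu}+\Psi_{vv}+2(1-2e^{u+v})\Psi_{uv}-\Psi_u-\Psi_v=-6 .
\end{equation}
Put $u_0=\log(\sqrt3/2)$ and $\beta(u)=-\log\cosh\max(0,u+\log2)$. The half $\{0\leq x\leq\frac12,\ r\geq1\}$ of the usual fundamental domain corresponds to
\[
\mathcal R=\{(u,v)\mid u\geq u_0,\ \beta(u)\leq v\leq-|u|\},
\]
with $v=\beta(u)$ along $x=\frac12$. Note that $\beta(u_0)=u_0$. Finally, let $G(u)=\Psi(\frac12+\ii e^u)$ for $u\geq u_0$, and $G(u)=G(u_0)$ for $u\leq u_0$.

\begin{proposition}\label{prop:concave}
On $\mathcal R$ the Hessian of $\Psi$ with respect to $(u,v)$ is negative definite, and $\Psi_{uv}<0$. On $[u_0,\infty)$ we have $6-G'>0$ and $6-G'+G''>0$.
\end{proposition}

\begin{proof}
Let $\partial$ be the derivative with respect to $x^2$ at fixed $y$. Put $P=\partial H$, $Q=-\partial^2H$, $R=-y\,\partial H_y$. Since $x^2=e^{u-v}-e^{2u}$, we find
\begin{gather*}
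\Psi_u=6+yH_y+(x^2-y^2)P,\qquad \Psi_v=-r^2P,\\
b:=-\Psi_{uv}=r^2\bigl(P-R+(y^2-x^2)Q\bigr),\qquad d:=-\Psi_{vv}=r^4Q-r^2P .
\end{gather*}
Put $a=-\Psi_{uu}$. For the first assertion it suffices to show that $b>0$, $d>b$ and $a>b$.

Let $S(t)=\sin t/t$ and $J(t)=3(\sin t-t\cos t)/t^3$. Then
\begin{gather*}
P=48\pi^2\sum m\sigma(m)q^mS(ms),\qquad R=96\pi^3y\sum m^2\sigma(m)q^mS(ms),\\
Q=32\pi^4\sum m^3\sigma(m)q^mJ(ms).
\end{gather*}
We use the classical products $S=\prod(1-t^2/k^2\pi^2)$ and $J=\prod(1-t^2/j_k^2)$. Here the $j_k$ are the positive roots of $\tan t=t$, so that $k\pi<j_k<(k+1)\pi$, $j_1=4.49\ldots>\sqrt2\,\pi$ and $\sum j_k^{-2}=1/10$. For $0\leq s\leq\pi$ and $\chi=S(s)/J(s)$, comparing factors gives
\[
J(s)\leq e^{-s^2/10},\qquad 1-4x^2\leq\chi\leq\frac{1-4x^2}{1-2x^2}\leq1-2x^2 .
\]
We have $|S(ms)|\leq S(s)$. We also have $|J(ms)|\leq J(s)$, because $J$ decreases on $[0,j_1]$, while $|J(t)|\leq3\sqrt{1+t^2}/t^3<J(\pi)$ for $t\geq j_1$. On $\mathcal R$ we have $q<0.00434$, so $\sum_{m\geq2}m^k\sigma(m)q^{m-1}$ is less than $0.027$, $0.053$, $0.107$ for $k=1,2,3$. Writing $Q_1=32\pi^4qJ(s)>0$ for the first term of $Q$, we obtain
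\begin{gather*}
0.893\leq Q/Q_1\leq1.107,\qquad 0.147\chi\leq P/Q_1\leq0.157\chi,\\
0.9\,y\chi\leq R/Q_1\leq1.006\,y\chi .
\end{gather*}

Since $r\geq1$, these bounds give
\[
R-P\leq(1.006r-0.147)\chi Q_1\leq0.859\,r^2(1-2x^2)Q_1<(r^2-2x^2)Q .
\]
Thus $b>0$. They also give $d-b=r^2(2x^2Q+R-2P)>0$.

Next we claim that $-yH_y\geq6$ on $\mathcal R$. The symmetry $\tau\mapsto1/\bar\tau$ exchanges $u$ and $v$. So $\Psi_u=\Psi_v$ on $r=1$, which says $-yH_y=6+2x^2P\geq6$ there. Moreover $-yH_y$ increases with $y$, as its derivative is at least $2\pi(1-48\pi y\sum m\sigma(m)q^m)>2\pi(1-0.6)$. This proves the claim.

By \eqref{eq:pde} and the claim,
\[
a-b=-yH_y+2y^2P-d+(1-4x^2/r^2)\,b\ \geq\ 6+2y^2P-d .
\]
We have $r-y=x^2/(r+y)\leq0.536x^2$, and therefore
\[
r^4Q_1\leq32\pi^4r^4e^{-2\pi r}e^{-x^2/2}.
\]
The function $32\pi^4r^4e^{-2\pi r}$ is less than $5.83$ for $r\geq1$ and less than $1.8$ for $r^2\geq2$. If $r^2\geq2$, it follows that $d\leq r^4Q<2$. If $r^2\leq2$, we use
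\[
Q-P\leq(0.96+0.588x^2)Q_1\leq e^{x^2/2}Q_1
\]
to get $d=r^4(Q-P)+(r^4-r^2)P<5.83+2y^2P$. In both cases $a>b$.

Finally, on $x=\frac12$ we have $P=0$. Thus $6-G'=-yH_y>0$, and $6-G'+G''=y^2H_{yy}=-y^2H_{xx}=y^2Q>0$.
\end{proof}

\begin{definition}
Let $\Phi(u,v)$ be the symmetric function on the half plane $u+v\leq0$ which for $u\geq v$ equals $\Psi$ on $\mathcal R$ and $G(u)$ off $\mathcal R$.
\end{definition}

The pieces fit together to first order. Indeed $\Psi_v=0$ on $x=\frac12$, we have $\Psi_u=\Psi_v$ on $u=v$, and $e^{\pi\ii/3}$ is a critical point of $\Psi$. Hence $\Phi$ and $G$ are of class $C^{1,1}$, that is, they have locally Lipschitz first derivatives.

\section{The degree of a curve}\label{s:sharp}
We now transplant $\Phi$ to $\HH^n$. Define the $\Gamma(1)$-invariant function
\[
\phi(z)=\Phi(u,v),
\]
where $u\geq v$ are the two largest of the numbers $b_\kappa(z)$. This makes sense by \eqref{eq:two}. The Fourier expansion of $H$ gives
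\begin{equation}\label{eq:asym}
\phi=-2\pi\mu+6\log\mu+O(1)\qquad(\mu\geq1).
\end{equation}
The next lemma ensures that $\phi$ has no corner where the second nearest cusp changes.

\begin{lemma}\label{lem:third}
Any three distinct cusps satisfy $b_2+b_3\leq2\beta(b_1)$. The function $\phi$ is of class $C^{1,1}$.
\end{lemma}

\begin{proof}
Choose spanning vectors of the form $e,f,e+f$. In each coordinate,
\begin{equation}\label{eq:triangle}
|\zeta(\zeta-1)|^2=\bigl(|\zeta-\tfrac12|^2-\tfrac14\bigr)^2+Y^2 ,
\end{equation}
so $\log(Y/|\zeta(\zeta-1)|)\leq\beta(\log Y)$. The function $\beta$ is concave with slopes in $[-1,0]$. Put $\ell=-(c_2+c_3)/2$, so that $\ell\geq0$ and $\ell\geq c_1$ by \eqref{eq:ckl}. Then \eqref{eq:three} gives
\[
\tfrac12(b_2+b_3)\leq\beta(b_1-c_1)-\ell\leq\beta(b_1-\ell)-\ell\leq\beta(b_1).
\]

Put $G_0=G-G(u_0)$ and $\Phi_0(u,v)=\Phi(u,v)-G(u_0)-G_0(u)-G_0(v)$. Then $\Phi_0(u,v)$ vanishes if $u,v\leq u_0$, and also if $u\geq u_0$ and $v\leq\beta(u)$. We claim that
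\begin{equation}\label{eq:sum}
\phi=G(u_0)+\sum_\kappa G_0(b_\kappa)+\sum_{\{\kappa,\kappa'\}}\Phi_0(b_\kappa,b_{\kappa'}).
\end{equation}
This is clear at points where $u=\max b_\kappa\leq u_0$. Elsewhere, every cusp $\kappa$ other than the first two has $b_\kappa\leq\beta(u)\leq u_0$, and hence $b_\kappa\leq\beta(b_{\kappa'})$ for all $\kappa'$. So every term involving $\kappa$ vanishes, which proves \eqref{eq:sum}. The sums are locally finite and their terms are $C^{1,1}$.
\end{proof}

\begin{proposition}\label{prop:psh}
Along every nonconstant holomorphic disc in $\HH^n$ we have $\Delta\phi\geq-6A$. Suppose that equality holds on an open set. Then on a smaller open set $\phi=\Psi(b_1,b_2)$, where $(b_1,b_2)\in\mathcal R$ belong to two fixed cusps with $c_1+c_2=0$, and $\arg\zeta_1=\dots=\arg\zeta_n$ in their coordinate $\zeta\in\HH^n$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:third} it suffices to check the inequality almost everywhere. The $b_\kappa$ are real analytic. So, off a closed null set, $\phi$ is locally given by one of three formulas.

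If $\phi=G(u_0)$, the inequality is strict wherever $A>0$. If $\phi=G(b_1)$ with $b_1\geq u_0$, then
\[
\Delta\phi+6A=G''|\nabla b_1|^2+(6-G')A .
\]
This is positive wherever $A>0$, by \eqref{eq:b} and Proposition \ref{prop:concave}.

Otherwise $\phi=\Psi(u,v)$ with $(u,v)=(b_1,b_2)\in\mathcal R$. Choose $g=(e,f)$ of determinant one spanning the two cusps, and put $\theta=\arg\zeta$. By \eqref{eq:three},
\[
\nabla b_1=\av\xi,\qquad\nabla b_2=\av{\xi e^{-2\ii\theta}}.
\]
Write the Hessian of $\Psi$ as $-\sum_{k=1}^2(p_k\,du+q_k\,dv)^2$, with independent real linear forms. By the Cauchy--Schwarz inequality,
\begin{align*}
\Delta\phi&=-\sum_k\bigl|\av{\xi(p_k+q_ke^{-2\ii\theta})}\bigr|^2-(\Psi_u+\Psi_v)A\\
&\geq\bigl(\Psi_{uu}+\Psi_{vv}+2\av{\cos2\theta}\Psi_{uv}-\Psi_u-\Psi_v\bigr)A .
\end{align*}
The inequality of arithmetic and geometric means and \eqref{eq:two} give $\av{\cos2\theta}\leq1-2e^{u+v}$. As $\Psi_{uv}<0$, equation \eqref{eq:pde} yields $\Delta\phi\geq-6A$.

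If equality holds and $A>0$, then $c_1+c_2=0$, and both vectors $p_k+q_ke^{-2\ii\theta}$ are proportional to $\bar\xi$. Hence $e^{-2\ii\theta}$ is proportional to $(1,\dots,1)$.
\end{proof}

\begin{definition}
Suppose that $\Lambda=\fa e\oplus\fa f$ and that $g=(e,f)$ has totally positive determinant. The closure of the image of $\{\zeta_1=\dots=\zeta_n\}$ in $X$ or $X_{ch}$ is called a \emph{diagonal}.
\end{definition}

\begin{theorem}\label{thm:sharp}
Every curve $C$ in $X$ satisfies
\[
12\,L\cdot C\geq n\sum_x\nu(\lambda_x).
\]
Equality holds if and only if the image of $C$ is a diagonal.
\end{theorem}

\begin{proof}
By \eqref{eq:asym}, the function $\phi$ is bounded above on $C^\circ$ and equals $(\nu(\lambda_x)+o(1))\log|t|$ at a puncture. Lemma \ref{lem:green} and Proposition \ref{prop:psh} give $2\pi\sum\nu(\lambda_x)\leq6\Area(C)$. By \eqref{eq:degrees} this is the stated inequality. Diagonals attain it, since $\SL_2(\ZZ)\backslash\HH$ has area $\pi/3$ and one cusp, at which $M=\OOO$ and $\lambda=1$.

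Suppose that equality holds. Then $C$ has a puncture $x$, and $\Delta\phi=-6A$ on $C^\circ$. Apply Proposition \ref{prop:psh} near $x$, so that the first cusp is the one that $x$ maps to. The holomorphic functions $\zeta_j/\zeta_1$ are real on an open set, hence constant. As $C^\circ\to X^\circ$ is proper, the curve lifts onto the half plane $\{\zeta=\alpha\tau\}$, where $\alpha=\lambda_x/\nu(\lambda_x)$.

On this half plane $b_1=\log\im\tau$ and $b_2=\log(\im\tau/|\tau|^2)$. So $\phi-\Psi(\tau)$ vanishes on an open set. Being harmonic, it vanishes identically. It follows that $\Psi$ is invariant under $\tau\mapsto\tau+\nu(\lambda_x)$. Thus $\nu(\lambda_x)\in\ZZ$ and $\alpha\in F$.

Replacing $e$ by $\alpha e$, we may assume $\alpha=1$ and $c_1=c_2=0$. Letting $\tau\to1$ vertically and using \eqref{eq:asym}, we get $c_3=0$ as well. So all $\fd_{kl}$ are trivial, which gives $\fa_1=\fa_2$ and $\Lambda=\fa_1e\oplus\fa_1f$.
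\end{proof}

\begin{corollary}\label{cor:nef}
If $\Gamma\subset\Gamma(\fn)$ and $t_0=\frac n{12}\Norm(\fn)^{1/n}$, then $L-t_0D$ is nef and big on $X_{ch}$, and $L-tD$ is ample for $0<t<t_0$. For $\Gamma=\SL_2(\OOO)$, the class $L-tD$ is ample if and only if $0<t<n/12$.
\end{corollary}

\begin{proof}
On curves in $D$ the class $L$ is trivial and $-D$ is positive. On other curves $L-t_0D$ is nonnegative by Theorem \ref{thm:sharp}, \eqref{eq:hnu} and \eqref{eq:degrees}. So it is nef. Ampleness for $0<t<t_0$ follows because $L-tD$ is ample for small $t>0$. For $\SL_2(\OOO)$ there is a diagonal, and $12L-nD$ has degree zero on it.

The function $\phi-6\av{\log y}$ is plurisubharmonic, and is the weight of a metric on $\frac{12}nL$. In the coordinate of a cusp it is at most $-2\pi\Norm(\fn)^{1/n}h(\im\zeta)+O(1)$. The logarithm of the modulus of a local equation of $D$ is $-2\pi h(\im\zeta)+O(1)$. So the curvature defines a closed positive current in the class $\frac{12}n(L-t_0D)$, after pulling back to a resolution of a torsion-free cover. The proof of Proposition \ref{prop:psh} shows that this current is smooth and positive definite near a general point of $\HH^n$, since there the $\theta_j$ are not all equal. A class containing such a current is big \cite[Theorem 1.2]{Bou}.
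\end{proof}

\begin{corollary}\label{cor:height}
Let $\mathcal A$ be a nonisotrivial semistable abelian variety of dimension $n$ over $\CC(C)$, with an action of $\OOO$. Let $\omega$ be the Hodge line bundle of its N\'eron model, and let $c_x$ be the order of the component group at $x$. Then
\[
\deg\omega\geq\frac n{12}\sum_{x\ \mathrm{bad}}c_x^{1/n}.
\]
Equality holds if and only if, over a finite extension, $\mathcal A\simeq E\otimes_\ZZ\fa$ for an elliptic curve $E$ and an ideal $\fa$.
\end{corollary}

\begin{proof}
Both sides are multiplied by the degree under base change. So we may assume that $\mathcal A$ defines a curve in $X$, with $\Lambda$ the first homology of a fibre and $L\cdot C=\deg\omega$. If $T$ is the local monodromy at a bad place $x$, then $c_x$ is the order of the torsion of $\Lambda/(T-1)\Lambda$. This is $\Norm(\lambda_xM^{-1})=\nu(\lambda_x)^n$. The diagonals parametrize the varieties $E\otimes\fa$.
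\end{proof}

\section{The canonical model in high dimension or level}\label{s:high}
The condition that makes $K$ nef turns out to control the elliptic points as well.

\begin{theorem}\label{thm:high}
Let $\Gamma\subset\Gamma(\fn)$, and suppose that $n\Norm(\fn)^{1/n}\geq6$. Then $X_{ch}$ has canonical singularities, and $K$ is nef and big. Moreover $X_{ch}$ is the canonical model unless
\[
(n,\fn)=(6,\OOO),\quad(3,2\OOO)\quad\text{or}\quad(2,3\OOO).
\]
In these cases the canonical model is obtained by contracting the diagonals on which $K$ has degree zero. For $\Gamma=\Gamma(\fn)$ these are all the diagonals.
\end{theorem}

For $n=2,3,4,5$ the hypothesis reads $\Norm(\fn)\geq9,8,6,3$ respectively.

\begin{proof}
Let $\gamma\in\Gamma$ be elliptic, with eigenvalues $e^{2\pi\ii\alpha_j}$, $0<\alpha_j<1$, on the tangent space at its fixed point. The numbers $4\sin^2\pi\alpha_j$ are the conjugates of $4-({\rm tr}\,\gamma)^2$. This is a nonzero multiple of $\det(\gamma-1)\in\fn^2$. If $\sum\alpha_j<1$, the concavity of $\log\sin$ gives
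\[
\Norm(\fn)^{1/n}\leq2\sin\pi\av\alpha<2\sin(\pi/n)\leq\max(1,6/n),
\]
which is impossible. So $\sum\alpha_j\geq1$, and the quotient singularities are canonical by the Reid--Tai criterion \cite{Reid}.

By Corollary \ref{cor:nef}, $K$ is nef and big. By the base point free theorem \cite{KM}, there is a birational morphism to the canonical model that contracts exactly the curves with $K\cdot C=0$. Such a curve meets $D$ and does not lie in it. For it, equality holds throughout
\[
2L\cdot C\geq\frac n6\sum\nu(\lambda_x)\geq\frac n6\Norm(\fn)^{1/n}\,D\cdot C\geq D\cdot C .
\]
So it is a diagonal, and the ray of $\lambda_x$ contains both a generator of $M$ and a generator of $\fn M$. Hence $\fn=m\OOO$ for a positive integer $m$, and $nm=6$. Conversely, for $\Gamma=\Gamma(m)$ with $nm=6$, all three equalities hold on every diagonal.
\end{proof}

\section{Modular curves}\label{s:modular}
For the rest of the paper $n\in\{3,4,5\}$ and $\Gamma=\Gamma(1)$. We regard $X_{ch}$ as an orbifold with local groups in $\Gamma/\{\pm1\}$. A statement holds \emph{for large $F$} if it holds once every subfield of $F$ other than $\QQ$ has discriminant above some bound. The bound may depend on the parameters in the statement, but not on $\Lambda$. Constants, including those implied by $\lesssim$ and $\asymp$, never depend on $F$, $\Lambda$ or the curve under discussion. We use largeness only in the following form:
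\begin{equation}\label{eq:large}
\parbox{0.82\textwidth}{for large $F$, every element of $F$ with bounded denominator and bounded conjugates is rational.}
\end{equation}

\begin{definition}
A matrix $g=(e,f)\in\GL_2(F)$ is an \emph{$N$-frame} if $N\Lambda\subset\fa e\oplus\fa f\subset\Lambda$ for some fractional ideal $\fa$. A coset $V=gF^\times\GL_2(\QQ)$ has \emph{level $N$} if it contains an $N$-frame. In the coordinate of $g$ we put
\[
\psi_{jk}=\frac{|\zeta_j-\zeta_k|^2}{Y_jY_k},\qquad\psi_V=\sum_{j<k}\psi_{jk},\qquad T_V(B)=\{\psi_V\max(1,\mu)^2\leq B\}.
\]
These depend only on $V$. If $V$ contains a matrix with totally positive determinant, then $\{\psi_V=0\}$ is a copy of $\HH$, and the closure of its image in $X_{ch}$ is a \emph{modular curve}. Otherwise $\psi_V\geq4$.
\end{definition}

There are finitely many cosets of level $N$ modulo $\Gamma$, by the finiteness of the class number and of the group of units modulo squares. The group $\Gamma_V=\Gamma\cap g\SL_2(\QQ)g^{-1}$ preserves the lattice $\Lambda\cap(\QQ e+\QQ f)$. So it is a subgroup of finite index in $\SL_2(\ZZ)$, containing $-1$.

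We record three consequences of the definition. For an $N$-frame and the cusp $Fe$,
\begin{equation}\label{eq:frame}
N\OOO\subset M\subset N^{-1}\OOO,\qquad\mu_{Fe}\asymp(Y_1\cdots Y_n)^{1/n}.
\end{equation}
If $g,g'$ are $N$-frames and $\gamma=g^{-1}g'$, then $\gamma$ has entries in $N^{-1}\fa/\fa'$ and $\gamma^{-1}$ has entries in $N^{-1}\fa'/\fa$. Therefore
\begin{equation}\label{eq:denominator}
\gamma_{ab}\gamma_{cd}/\det\gamma\in N^{-2}\OOO\qquad\text{for all }a,b,c,d.
\end{equation}
Lastly,
\begin{equation}\label{eq:ratio}
Y_j/Y_k+Y_k/Y_j\leq2+\psi_{jk}.
\end{equation}
We call an $N$-frame \emph{reduced at $z$} if $\zeta_1$ lies in the usual fundamental domain. This can be arranged by multiplying by an element of $\GL_2(\ZZ)$.

\begin{lemma}\label{lem:disjoint}
Fix $N$ and $B$. For large $F$, the sets $T_V(B)$ with $V$ of level $N$ are pairwise disjoint, and the stabilizer of such a $V$ in $\Gamma$ is $\Gamma_V$.
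\end{lemma}

\begin{proof}
Let $z\in T_V(B)\cap T_{V'}(B)$. Choose $N$-frames $g,g'$ reduced at $z$, with coordinates $\zeta,\tilde\zeta$. By \eqref{eq:frame} and \eqref{eq:ratio} we have $Y_j\asymp\mu_{Fe}\gtrsim1$ for all $j$. Hence $|\zeta_j-\zeta_k|^2\lesssim\psi_V\mu^2$ is bounded. The same holds for $g'$.

If $Fe\neq Fe'$, then $\mu_{Fe}\mu_{Fe'}\leq1$. So all $\zeta_j$ and $\tilde\zeta_j$ lie in a fixed compact subset of $\CC\setminus\RR$. The conjugates of $\gamma=g^{-1}g'$ are then bounded in $\PGL_2(\RR)$. The numbers \eqref{eq:denominator} are therefore rational, and $V=V'$.

If $Fe=Fe'$, then $\zeta=\alpha\tilde\zeta+\alpha'$ with $\alpha,\alpha'\in N^{-2}\OOO$. The conjugates of $\alpha$ are bounded, so $\alpha\in\QQ$. Then the differences $\alpha'_j-\alpha'_k$ are bounded. Applying \eqref{eq:large} to $\alpha'-\av{\alpha'}$ gives $\alpha'\in\QQ$. Again $V=V'$.

If $\gamma\in\Gamma$ stabilizes $V$, write $g^{-1}\gamma g=t\gamma_0$ with $\gamma_0$ a primitive integer matrix. By \eqref{eq:denominator}, $t^{-2}=\det\gamma_0$ divides $N^2$. So $t$ is rational.
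\end{proof}

\begin{proposition}\label{prop:modular}
Fix $N$. For large $F$, the modular curves of level $N$ are disjoint smooth suborbifolds of $X_{ch}$. They meet $D$ transversally, in torus orbits of dimension $n-1$. Let $Z$ be one of them, and suppose that $\Gamma_V$ has index $i$ in $\SL_2(\ZZ)$ and has $c$ cusps. Then
\[
K\cdot Z=ni/6-c,
\]
and the conormal bundle of $Z$ is $\Omega^{\oplus(n-1)}$, where $\Omega=\Omega^1_Z(\log\mathrm{cusps})$ has degree $i/6$.
\end{proposition}

\begin{proof}
In $X^\circ$ the first statement follows from Lemma \ref{lem:disjoint}. At a cusp of $\Gamma_V$, choose an $N$-frame with totally positive determinant for which this cusp is $Fe$. Let $\lambda\leq N$ be the positive generator of $M\cap\QQ$. By \eqref{eq:large}, every irrational totally positive $\lambda'\in M$ has $\av{\lambda'}>2N$. For $\omega\in\RR^n$ with $\av\omega=0$ and $|\omega_j|\leq\frac12$, consider the linear function $l_\omega(y)=\av{(1+\omega)y}/\lambda$. It equals $1$ at $\lambda$ and exceeds $1$ at every other totally positive point of $M$. So $\lambda$ is a vertex of $\Pi$, and
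\begin{equation}\label{eq:support}
h\leq l_\omega .
\end{equation}

Translation by $\lambda$ generates the stabilizer of the cusp in $\Gamma_V/\{\pm1\}$. Hence $Z$ crosses the orbit attached to $\lambda$ transversally, and has local equations $\zeta_j-\zeta_1=0$, $j>1$, there. The image of $T_V(1)$ contains the part of a neighbourhood of this point that lies in $X^\circ$. So no other branch of a curve of level $N$ passes through the point.

It follows that $D\cdot Z=c$, while $L\cdot Z=ni/12$. Along $Z$, each of the forms $d(\zeta_j-\zeta_1)$ transforms under $\Gamma_V$ like $d\tau$, and $d\tau$ generates $\Omega$ at the cusp. This identifies the conormal bundle.
\end{proof}

\section{The other curves}\label{s:other}
We now show that every other curve has small intersection, compared with its degree, with the modular curves of level $N$ and with the boundary. Let $m_N(C)$ be the sum, over the points of $C$, of the order of vanishing of the ideal of the union of the modular curves of level $N$. In $X^\circ$ this order is computed on $\HH^n$. We start with curves inside $D$.

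\begin{lemma}\label{lem:boundary}
Fix $N$. For large $F$, the normalization $C$ of any irreducible curve in $D$ satisfies $4m_N(C)\leq-D\cdot C$.
\end{lemma}

\begin{proof}
We may assume $m_N(C)>0$. In the notation of the last proof, $C$ maps to the complete toric variety attached to $\lambda$, and meets its torus $T$. The cocharacter lattice of $T$ is the projection $M^\perp$ of $M$ to the hyperplane $\av y=0$. By \eqref{eq:large}, its shortest nonzero vector has length $s$ as large as we please.

At each point $x\in C$ that does not map to $T$, the orders of the characters define a vector $v_x\in M^\perp$. Subtract from $D$ the principal $\QQ$-divisor of $l_0$. Using \eqref{eq:support} with $\omega=-v_x/(2|v_x|)$, we get for $t\gg0$
\[
-D\cdot C=\sum_x(l_0-h)(t\lambda+v_x)\geq\frac1{2nN}\sum_x|v_x| .
\]

By Mahler's transference theorem \cite[Chapter VIII]{Cas}, the torus $T$ has $n-1$ independent characters of length $\lesssim1/s$. One of them, say $\chi$, is not constant on $C$. By \eqref{eq:frame} and \eqref{eq:denominator}, the modular curves of level $N$ meet $T$ in points of order dividing $N^3$. So $\chi^{N^3}-1$ vanishes at all these points, and $m_N(C)$ is at most its degree on $C$. This degree is $\lesssim s^{-1}\sum|v_x|$.
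\end{proof}

From now on $C$ is a curve in $X$. The next lemma is a form of the estimates in \cite[\S2]{BT}.

\begin{lemma}\label{lem:horo}
For $\rho\geq1$, the part of $C$ where $\mu>\rho$ has area at most $\Area(C)/\rho$. If $n_\delta(z)$ is the number of cusps with $\mu_\kappa(z)>\delta>0$, then
\[
\sum_x\nu(\lambda_x)\leq\delta\int_Cn_\delta A .
\]
\end{lemma}

\begin{proof}
Let $k(b)=1+b-e^b$ for $b\geq0$, and $k(b)=0$ for $b\leq0$. By \eqref{eq:b}, $\Delta k(b_\kappa-\log\delta)\geq-A$ where $\mu_\kappa>\delta$. The second assertion is Lemma \ref{lem:green} for $\delta\sum_\kappa k(b_\kappa-\log\delta)$. For the first, continue $k$ linearly beyond $b=\log\rho$ and apply the same lemma to $k(\log\mu)$. Its Laplacian is $(\rho-1)A$ where $\mu>\rho$, and at least $-A$ elsewhere.
\end{proof}

\begin{proposition}\label{prop:tube}
Fix $N$, $B\geq1$ and $\epsilon>0$. Let $U$ be the union of the sets $\{\psi_V\leq B,\ \mu\leq B\}$ over all $V$ of level $N$. For large $F$, every curve $C$ in $X$ whose image is not a modular curve of level $N$ satisfies
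\[
\Area(C\cap U)+m_N(C)\leq\epsilon\Area(C).
\]
\end{proposition}

\begin{proof}
Implied constants in this proof depend only on $N$ and $B$. We choose first a small $\delta\in(0,1)$, then a large $\rho>B$, and then take $F$ large.

Let $k$ be a smooth concave function with $k''\geq-\delta$, such that $k'=1$ on $(-\infty,\log B]$ and $k=0$ on $[R,\infty)$ for some $R=R(B,\delta)$. Let $p$ be a smooth convex function with $p=0$ on $(-\infty,\log\rho]$ and $p'=2$ on $[1+\log\rho,\infty)$. Put
\[
\ell_V=\log\psi_V+p(\log\mu),\qquad\varphi=\sum_{V\text{ of level }N}k(\ell_V)\leq0,\qquad r=e^{1+R/2}\rho .
\]
The term $k(\ell_V)$ is supported in $T_V(r^2)$, so the supports are disjoint by Lemma \ref{lem:disjoint}. Near any point of a modular curve of level $N$, including its cusps, $\varphi=\log\sum|\zeta_j-\zeta_1|^2+O(1)$. We will apply Lemma \ref{lem:green} to $\varphi$, using
\[
\Delta k(\ell_V)=k'\,\Delta\ell_V+k''\,|\nabla\ell_V|^2 .
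\]

Consider the first term. The logarithm of a sum of exponentials is convex, so
\[
\Delta\log\psi_V\geq\sum_{j<l}\frac{\psi_{jl}}{\psi_V}\bigl(|\xi_j|^2+|\xi_l|^2\bigr)\geq0 .
\]
Where $\psi_V\leq B$, the triangle inequality and \eqref{eq:ratio} give $\sum_l\psi_{jl}\gtrsim\psi_V$ for each $j$. Thus $\Delta\varphi\gtrsim A$ on $U$. Also $\Delta p(\log\mu)$ vanishes where $\mu<\rho$, and is at least $-2A$ elsewhere. Lemmas \ref{lem:green} and \ref{lem:horo} therefore give
\begin{equation}\label{eq:reduce}
\Area(C\cap U)+m_N(C)\lesssim\frac{\Area(C)}\rho+\delta\int_S|\nabla\ell_V|^2 ,
\end{equation}
where $S$ is the part of $C^\circ$ on which $0\leq\ell_V\leq R$ for some (unique) $V$.

Differentiating and using \eqref{eq:ratio}, we find
\begin{equation}\label{eq:gradient}
|\nabla\ell_V|^2\lesssim A+\frac1{\psi_V}\sum_{j<l}\frac{|\zeta_j'-\zeta_l'|^2}{Y_jY_l}\lesssim\Bigl(1+\frac1{\psi_V}\Bigr)A .
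\end{equation}
On $S$ we have $\min(1,\rho/\mu)^2\leq\psi_V\leq(r/\mu)^2$. So the part of $S$ where $\mu\leq\rho$ contributes $\lesssim\Area(C)$ to the integral. By Lemma \ref{lem:horo}, the part where $\rho<\mu\leq2r$ contributes $\lesssim r^2\rho^{-3}\Area(C)$.

There remains the part $S'$ where $\mu>2r$. At a point of $S'$ take a reduced $N$-frame $g$ of $V$. Since $\psi_V<\frac14$, its determinant is totally positive and $Y_j/Y_l<2$. Since $\mu_{Fe}\gtrsim1$ and $\rho$ is large, \eqref{eq:two} forces $\mu=\mu_{Fe}\asymp Y_j$. Hence
\begin{equation}\label{eq:deep}
|\zeta_j-\zeta_l|\lesssim r,\qquad|\nabla\ell_V|^2\lesssim A+\rho^{-2}\sum_{j<l}|\zeta'_j-\zeta'_l|^2 .
\end{equation}

We control the last sum with an auxiliary function. For an $N$-frame $g$ with totally positive determinant, let $W$ be the constant multiple of $\im\zeta$ whose geometric mean is $\mu_{Fe}$. The constant is $\asymp1$. Put
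\[
\vartheta_g=\frac1{2n}\sqrt{r^2+|W-\av W|^2}-\av W,\qquad\text{so that }\ -\av W<\vartheta_g\leq r-\tfrac12\av W .
\]
On the horoball $\{\mu_\kappa>1\}$ let $\vartheta$ be the maximum of $-3\mu_\kappa$ and of all $\vartheta_g$ with $Fe=\kappa$. It is $\Gamma$-invariant, and it is plurisubharmonic because it is a convex function of $\im\zeta$. Where $\mu\geq r$, only terms with $\av W\leq8\mu$ matter. So there
\[
-3\mu\leq\vartheta\leq r,\qquad|\nabla\vartheta|^2\lesssim\mu^2A .
\]
Apply Lemma \ref{lem:green} to $\chi(\mu/r)\vartheta$, where $\chi$ is a fixed smooth cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The terms involving derivatives of $\chi$ are $O(rA)$ and are supported where $r<\mu<2r$. With Lemma \ref{lem:horo} we get
\begin{equation}\label{eq:mass}
\int_{S'}\Delta\vartheta\lesssim\Area(C).
\end{equation}

Now return to the point of $S'$ and its frame $g$. There $\mu/2<W_j<2\mu$, so $\vartheta_g>-2\mu$. Another $N$-frame $g'$ at the same cusp replaces $W$ by $\alpha W$, where $\alpha$ is, up to a factor $\asymp1$, a totally positive element of $N^{-2}\OOO$. By \eqref{eq:large}, either $\alpha=1$ or $\av\alpha\geq12$. In the second case $\vartheta_{g'}\leq r-3\mu<-2\mu$. Thus $\vartheta=\vartheta_g$ near the point. As $|W-\av W|\lesssim r$, it follows that
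\[
\Delta\vartheta\gtrsim r^{-1}\sum_{j<l}|\zeta_j'-\zeta_l'|^2 .
\]
By \eqref{eq:deep} and \eqref{eq:mass}, the set $S'$ contributes $\lesssim(1+r\rho^{-2})\Area(C)$.

Altogether the right side of \eqref{eq:reduce} is $\lesssim(\delta+r^2\rho^{-3})\Area(C)$. The ratio $r/\rho$ depends only on $B$ and $\delta$. So this is small once $\delta$ is small and $\rho$ is large.
\end{proof}

\begin{proposition}\label{prop:small}
For every $\epsilon>0$ there is an $N$ with the following property. For large $F$, every curve $C$ in $X$ whose image is not a modular curve of level $N$ satisfies
\[
D\cdot C+m_N(C)\leq\epsilon\,L\cdot C .
\]
\end{proposition}

\begin{proof}
Fix a small $\delta>0$, and put $N=\lfloor\delta^{-3n}\rfloor!$. Suppose that at some point $z$ three cusps have $\mu_\kappa>\delta$, and span them by $e,f,e+f$. By \eqref{eq:two} we have $\mu(z)\leq1/\delta$ and $\Norm\fd_{kl}\leq\delta^{-n}$. Put $\fa=\fa_1\fd_{23}=\fa_2\fd_{13}$. Then $\fa e\oplus\fa f$ has index $\Norm(\fd_{12}\fd_{13}\fd_{23})$ in $\Lambda$, so $(e,f)$ is an $N$-frame.

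Adding the equations \eqref{eq:three} gives
\[
\prod_j\frac{Y_j^3}{|\zeta_j(\zeta_j-1)|^2}\geq\delta^{3n}.
\]
By \eqref{eq:triangle}, each factor is at most $1$ and tends to zero at infinity in $\CC\setminus\RR$. So the $\zeta_j$ lie in a compact set depending only on $\delta$. Thus $z$ lies in the set $U$ of Proposition \ref{prop:tube}, for some $B=B(\delta)$.

Any further cusp with $\mu_\kappa(z)>\delta$ has the form $F(\alpha e+f)$, and the same argument applies to the frame $(\alpha e,f)$. Hence $\alpha\in N^{-2}\OOO$ has bounded conjugates. So $n_\delta$ is bounded by a constant $n_0(\delta)$, and $n_\delta\leq2$ outside $U$. By \eqref{eq:hnu} and Lemma \ref{lem:horo},
\[
D\cdot C\leq2\delta\Area(C)+\delta\,n_0(\delta)\Area(C\cap U).
\]
Proposition \ref{prop:tube} now gives $D\cdot C+m_N(C)\leq3\delta\Area(C)$ for large $F$. We conclude by \eqref{eq:degrees}.
\end{proof}

\section{The canonical model in dimensions three, four and five}\label{s:low}
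We can now assemble the preceding results. Call a modular curve $Z$ \emph{small} if the index $i$ and the number of cusps $c$ of $\Gamma_V\subset\SL_2(\ZZ)$ satisfy
\[
a_Z:=6c/i-n\geq0 .
\]
The genus formula gives $c\leq2+i/6$, so a small curve has $i\leq6$. Inspection of the subgroups of index at most six gives Table \ref{table}. The curves in its first row are the diagonals, since $\SL_2(\ZZ)$ spans the ring of integer matrices. The second row occurs, for instance, when $\Lambda=\OOO\oplus\mathfrak p$ for a prime $\mathfrak p\neq2\OOO$ over $2$.

\begin{table}[htb]
\begin{center}
\begin{tabular}{|c|c|c||c|c|c|}
\hline
$\Gamma_V$&$i$&$c$&$n=3$&$n=4$&$n=5$\\
\hline
$\SL_2(\ZZ)$&1&1&3&2&1\\
$\Gamma_0(2)$&3&2&1&0&\\
the subgroup of index $2$&2&1&0&&\\
$\Gamma_0(3)$&4&2&0&&\\
$\Gamma(2)$, $\Gamma_0(4)$&6&3&0&&\\
\hline
\end{tabular}
\end{center}
\medskip
\caption{The small modular curves and the values of $a_Z$}\label{table}
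\end{table}

\begin{theorem}\label{thm:low}
There is a constant $d_0$ with the following property. Let $F$ have degree $n\in\{3,4,5\}$, suppose that every subfield of $F$ other than $\QQ$ has discriminant greater than $d_0$, and let $\Gamma=\SL(\Lambda)$.
\begin{enumerate}
\item The variety $X_{ch}$ has canonical singularities. Its irreducible curves with $K\cdot C\leq0$ are exactly the small modular curves. They are disjoint and finite in number.
\item Let $\pi\colon\tilde X\to X_{ch}$ be the orbifold blowup of the small curves with $a_Z>0$. Its exceptional divisors are $E_Z\simeq Z\times\PP^{n-2}$. The divisor $\tilde K=\pi^*K-\sum a_ZE_Z$ is big and semiample, and its section ring is the canonical ring of $X_{ch}$.
\item The resulting birational morphism from $\tilde X$ to the canonical model contracts exactly the curves $Z\times\{\mathrm{point}\}\subset E_Z$ and the small curves with $a_Z=0$.
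\item The canonical volume is
\[
2\,n!\,|\zeta_F(-1)|+(-D)^n+\frac16\sum_{Z\ \mathrm{small}}i_Z\,a_Z^n .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:large}, the trace of an elliptic element is rational. So the element acts with order $2$ or $3$, its rotation numbers add up to at least $n/3\geq1$, and the singularities are canonical.

Take $N$ from Proposition \ref{prop:small} with $\epsilon=1/3$. Then every curve $C$ in $X$ that is not modular of level $N$ satisfies
\begin{equation}\label{eq:final}
K\cdot C-3m_N(C)\geq L\cdot C>0 .
\end{equation}
A small modular curve of any level has nonpositive canonical degree, because $h(\lambda_x)\geq1$ at each cusp of $\Gamma_V$. So it has level $N$. Since $K$ is positive on curves in $D$, statement (1) follows from Proposition \ref{prop:modular}.

The same proposition gives $K\cdot Z=-a_Z\deg\Omega$ and $E_Z=Z\times\PP^{n-2}$. It also gives $-E_Z|_{E_Z}=\Omega+\mathcal H$, where $\mathcal H$ is the hyperplane class. Hence
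\begin{equation}\label{eq:restrict}
\tilde K|_{E_Z}\equiv a_Z\mathcal H .
\end{equation}
So $\tilde K$ is nonnegative on the curves in $E_Z$, and zero exactly on those of the form $Z\times\{\mathrm{point}\}$. On the other modular curves of level $N$ it agrees with $K$, as they miss the centre of the blowup. On any remaining curve $C$ it has degree at least $K\cdot C-3m_N(C)$, because $a_Z\leq3$. This is positive by \eqref{eq:final} or, if $C\subset D$, by Lemma \ref{lem:boundary}. Thus $\tilde K$ is nef, and its curves of degree zero are those listed in (3).

By \eqref{eq:final}, the class $\tilde K-\pi^*L$ is nonnegative on all curves not contained in a certain proper closed subset. It is therefore pseudoeffective \cite{BDPP}, and $\tilde K$ is big.

Suppose that a nonzero section of $mK$ vanishes to order exactly $k$ along $Z$. Its leading Taylor coefficients are sections of $mK|_Z+k\Omega$, not all zero. This line bundle has degree $(k-ma_Z)\deg\Omega$, so $k\geq ma_Z$. Hence $K$ and $\tilde K$ have the same section ring. As the singularities of $X_{ch}$ are canonical, this is the canonical ring, and it is finitely generated \cite{BCHM}. A nef and big divisor with finitely generated section ring is semiample \cite[Theorem 2.3.15]{Laz}. This proves (2) and (3).

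The canonical volume is $\tilde K^n$. By \eqref{eq:restrict},
\[
\tilde K^n-K^n=-\sum_Za_ZE_Z\cdot\sum_{k=0}^{n-1}\tilde K^k(\pi^*K)^{n-1-k}=-\sum_Za_Z^{n-1}K\cdot Z=\frac16\sum_Zi_Za_Z^n .
\]
Finally $K^n=(2L)^n+(-D)^n$, and $(2L)^n=2\,n!\,|\zeta_F(-1)|$ by Siegel's volume formula \cite[Chapter IV]{vdG}.
\end{proof}

\begin{remark}\label{rem:five}
Statement (1) fails for $\SL_2(\OOO)$ over every quartic field containing $\sqrt5$. Indeed, let $L_0$ and $D_0$ be the Hodge bundle and the boundary of the Hilbert modular surface of $\QQ(\sqrt5)$, which maps to $X$. A curve $C$ in this surface has $K\cdot C\leq(4L_0-D_0)\cdot C$. We have $L_0^2=1/30$ and $D_0^2=-1$ \cite{vdG}, so $(4L_0-D_0)\cdot(6L_0-D_0)=-1/5$. The class $6L_0-D_0$ is a limit of ample classes by Corollary \ref{cor:nef}. So the image of the surface is covered by curves on which $K$ is negative.
\end{remark}

\end{document}
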